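\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newcommand{\sub}[1]{\par\medskip\refstepcounter{equation}\noindent(\theequation)\ \textit{#1}\ }
\newcommand{\on}{\operatorname}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\bU}{\mathbb{U}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cB}{\mathscr{B}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cS}{\mathscr{S}}
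\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\XX}{\mathbf{X}}
\newcommand{\LG}{{}^LG}
\newcommand{\Lg}{{}^L\mathfrak{g}}
\newcommand{\hg}{\widehat{\mathfrak g}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\hLoc}{\widehat{\mathrm{Loc}}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Sym}{\on{Sym}}
\newcommand{\Res}{\on{Res}}
\newcommand{\gr}{\on{gr}}
\newcommand{\Ext}{\on{Ext}}
\newcommand{\RG}{\mathbf{R}\Gamma}
\newcommand{\RHom}{\mathbf{R}\mathrm{Hom}}
\newcommand{\lz}{(\!(z)\!)}

\begin{document}
\title{\textbf{Geometric Langlands Correspondence Near Opers\\ with Arbitrary Singularities}}
\author{Claude}
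\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Let $G$ be a simply connected complex semi-simple group, $\Sigma$ a smooth projective curve of any genus $g$, and $D$ an effective divisor with $2g-2+\deg D>0$. We consider the formal neighborhood of opers in the stack of $\LG$-connections with poles bounded by $D$. We identify its derived category of coherent sheaves with the thick closure of $\cD$ among the weakly equivariant $\cD$-modules on the stack of $G$-bundles with level $D$ structure. No condition is placed on the polar parts. The equivalence is compatible with the Hecke functors to all orders, and its kernel is unique. This extends the unramified theorem of Frenkel and Teleman to arbitrary tame and wild ramification.
\end{abstract}

\section{Introduction}

For a reductive group $G$ and a smooth projective complex curve $\Sigma$, the de Rham form of the geometric Langlands correspondence compares $\cD$-modules on the moduli stack $\Bun_G$ with sheaves on the stack of flat bundles for the dual group $\LG$. Without ramification, it is now a theorem \cite{glc}. Much less is known when the connections have poles. There are equivalences in special cases, such as rank two on the projective line with a polar divisor of degree four \cite{af}. For simple poles and general $G$, eigensheaves and the spectral action are studied in \cite{fa}, and a local ingredient of the expected equivalence is established in \cite{nam}.

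The first part of the unramified theory to be understood for all groups concerns \emph{opers}. Beilinson and Drinfeld \cite{bd} identified the global sections of the sheaf $\cD^s$ of critically twisted differential operators on $\Bun_G$ with the functions on opers, and obtained Hecke eigensheaves from this. Frenkel and Teleman \cite{ft} showed that the full cohomology of $\cD^s$ is the algebra of differential forms on opers. They deduced an equivalence between the thick closure of $\cD^s$ and the derived category of the formal neighborhood of opers. Their equivalence was canonical only to first order, and its Hecke property was left open; both points are now covered by \cite{glc}. In the presence of poles, the Beilinson--Drinfeld construction still gives commuting differential operators and eigensheaves \cite{fr,fft,zhu,efk}, and the local $\Ext$-algebra of Verma modules is computed in \cite{ftloc}. We know of no earlier computation of the global $\Ext$-algebra with poles for general $G$.

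In this paper we prove the theorem of Frenkel and Teleman with arbitrary ramification. Let $G$ be semi-simple and simply connected, let $\Sigma$ have any genus $g$, and let $D$ be any effective divisor with $2g-2+\deg D>0$. On the spectral side we take the stack $\Loc_D$ of $\LG$-bundles with a connection whose poles are bounded by $D$. It contains the affine space $\Op_D$ of opers with singularities bounded by $D$, and it maps to the space $\PP$ of characteristic polynomials of polar parts. Every meromorphic oper lies in some $\Op_D$, so resonant residues, nilpotent leading terms and fractional slopes are all included. On the automorphic side we take critically twisted $\cD$-modules on the stack $\Bun_{G,D}$ of bundles trivialized along $D$, \emph{weakly equivariant} for changes of trivialization. Write $\cD_D$ for the sheaf of differential operators, seen in this category. We prove that
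\[
\Ext^\bullet(\cD_D;\cD_D)\;\cong\;\Omega^\bullet[\Op_D/\PP],
\]
the algebra of \emph{relative} differential forms. Our main result, Theorem~\ref{main}, is an exact equivalence
\[
\mathbf{D}^b\Coh(\hLoc_D)\;\xrightarrow{\ \sim\ }\;\text{thick closure of }\cD_D,
\]
where $\hLoc_D$ is the formal neighborhood of $\Op_D$. Its kernel is a Hecke eigensheaf for the universal connection and matches central characters with polar parts. These two properties determine it up to isomorphism. By fixing the polar parts, we also obtain the theorem for ordinary twisted $\cD$-modules on bundles with a Borel reduction along $D$ (Theorem~\ref{parabolic}). There the twist is arbitrary at simple points of $D$, and has a regular leading term at multiple points.

The plan is that of \cite{ft}: compute the cohomology of symbols, reduce to a substack of finite type, and quantize. Weak equivariance is what makes the second step work. The symbols are then functions on the stack of $K_\Sigma(D)$-valued Higgs bundles, and the weight estimate on unstable strata improves as $D$ grows. The first step rests on the theorem of Fishel, Grojnowski and Teleman \cite{fgt}. To deform $\cD_D$ we use derivations obtained by varying the level, an idea taken from \cite{bd,fg,ft}. We exponentiate them simultaneously and glue opers along the resulting gauge transformations. This identifies the base of the deformation with $\hLoc_D$, and gives commutativity and the Hecke property together.

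One would like an equivalence over all of $\Loc_D$. We do not prove this: our results concern the formal neighborhood of opers. We also do not show that every eigensheaf with eigenvalue an oper lies in the thick closure of $\cD_D$.

\section{Warm-up: the multiplicative group}

The case $G=\mathrm{GL}(1)$, which is not used later, explains the relative forms. We ignore components and automorphisms. Let $A$ be the Jacobian of $\Sigma$ and $A_D\to A$ the generalized Jacobian. The Lie algebra of $A_D$ is dual to $\Op_D=H^0(\Sigma;K_\Sigma(D))$, the space of connections on the trivial bundle. The differential operators on $A_D$ that are invariant under the kernel of $A_D\to A$ form the sheaf $\cD_D=\cO_A\otimes\bC[\Op_D]$ on $A$. Hence
\[
H^\bullet(A;\cD_D)=\bC[\Op_D]\otimes{\textstyle\bigwedge}^\bullet H^1(\Sigma;\cO).
\]
The space $H^1(\Sigma;\cO)$ is the normal space to $\Op_D$ in $\Loc_D$. It is also dual to $H^0(\Sigma;K_\Sigma)$, the tangent space to opers with fixed polar parts. In this case the Fourier transform of \cite{pr} gives an equivalence over all of $\Loc_D$.

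\section{The constructions of Hitchin and of Beilinson--Drinfeld, with poles}

\sub{Conventions.}
From now on $G$ is semi-simple and simply connected, with Borel subgroup $B$, Cartan subalgebra $\fh\subset\fb$ and Killing form $\kappa$. Put $K=K_\Sigma$ and $L=K(D)$. We assume $\deg L>0$, which excludes only genus $0$ with $\deg D\le2$ and genus $1$ with $D=0$. For $m\ge1$ we then have
\begin{equation}\label{vanish}
H^0(L^{-m})=H^0(KL^{-m-1})=0,\qquad H^1(KL^{m})=H^1(L^{m+1})=0 .
\end{equation}

Let $S$ be the support of $D$, or any one point if $D=0$, and let $\Sigma^o=\Sigma\setminus S$. Let $\bD$ and $\bD^\times$ be the unions of the formal disks and of the punctured disks at $S$. Choose a coordinate $z$ on each disk, and write $n$ for the multiplicity of $D$ at its center. Symbols such as $\fg\lz$, $G[[z]]$ and $z^n\fg[[z]]$ denote products over $S$, and $\Res$ is the sum of the residues. We set $G_D=G(\cO_D)$, and similarly for $B_D,\fg_D,\fh_D$.

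Fix a principal triple $(x_-,2\rho,x_+)$ in $\Lg$ and grade $\Lg$ by the eigenvalues of $\rho$. Let $V=\bigoplus V_m$ and $V^-=\bigoplus V^-_m$ be the centralizers of $x_+$ and $x_-$. Here $V_m$ and $V_m^-$ have degrees $m$ and $-m$, and $m\ge1$ runs over the exponents. The invariant form on $\Lg$ dual to $\kappa$ makes $V_m^-$ dual to $V_m$. The Kostant slice $x_-+V$ identifies $V$ with $\Lg/\!/\LG=\fg^\vee/\!/G$. This gives invariant polynomials $p_m:\fg^\vee\to V_m$ of degree $m+1$. We call $a\in V^-\lz$ \emph{homogeneous} if it lies in some $V_m^-\lz$.

\sub{The automorphic category.}
The stack $\Bun_{G,D}$ is a $G_D$-torsor over $\Bun_G$. Let $\fC_D$ be the derived (DG) category of weakly $G_D$-equivariant left $\cD$-modules on it, twisted by the square root of the canonical bundle of $\Bun_G$. By descent, each object has an underlying complex of $\cO$-modules on $\Bun_G$. We call the object a \emph{sheaf} if this complex is concentrated in degree $0$. The module $\cD_D\in\fC_D$ of twisted differential operators is characterized by
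\[
\RHom_{\fC_D}(\cD_D;\cM)=\RG(\Bun_G;\cM).
\]
Let $\ad$ be the universal adjoint bundle on $\Bun_G\times\Sigma$, and let $\pi$ be the projection to $\Bun_G$. The order filtration $F_r\cD_D$ has associated graded
\[
\Sym T,\qquad T:=\mathbf{R}\pi_*\,\ad(-D)[1].
\]

\sub{The Hitchin map.}
The spectrum of $\Sym T$ is the stack of bundles with a Higgs field $\phi\in H^0(\Sigma;\ad^\vee\otimes L)$. The $p_m$ map it to $\HH=\bigoplus V_m\otimes H^0(L^{m+1})$. By \eqref{vanish} there is an exact sequence $0\to\HH_0\to\HH\to\PP\to0$, where
\[
\HH_0=\bigoplus V_m\otimes H^0(KL^m),\qquad \PP=\bigoplus V_m\otimes H^0(L^{m+1}|_D).
\]
The dual spaces $\HH^\vee=\bigoplus V_m^-\otimes H^1(KL^{-m-1})$ and $\HH_0^\vee=\bigoplus V_m^-\otimes H^1(L^{-m})$ are both quotients of $V^-\lz$: send $a\in V_m^-\lz$ to the class of $a(z)\,(\partial/\partial z)^m$.

The following flatness statement is standard. We adapt the proof of \cite{gi}.

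\begin{proposition}\label{flat}
On small smooth affine charts of $\Bun_G$, the complex $\Sym T$ has cohomology only in degree $0$, and this cohomology is a non-zero free graded $\bC[\HH]$-module.
\end{proposition}

\begin{proof}
Let $\mathscr N$ be the fiber of the Hitchin map over $0$, and let $\Lambda\subset T^\vee\Bun_{G,D}$ be its pull-back. Let $\Lambda_0$ be the set of covectors whose pull-back vanishes at some point of $\Bun_{B,D}$, the stack of $B$-bundles trivialized along $D$. By generic smoothness, $\Lambda_0$ is a countable union of isotropic substacks, so $\dim\Lambda_0\le\dim\Bun_{G,D}$. A nilpotent Higgs field annihilates a Borel subalgebra at the generic point of $\Sigma$, hence annihilates the adjoint bundle of some $B$-reduction over $\Sigma$. Thus $\Lambda=G_D\cdot\Lambda_0$. Since $B_D$ preserves $\Lambda_0$,
\[
\dim\mathscr N\le\dim\Bun_G+\deg D\cdot\dim G/B .
\]
On a chart, represent $T$ by a complex $E^{-1}\to E^0$ of free modules. Then $\Sym T$ is the Koszul complex of $E^{-1}$ over $\Sym E^0$. A basis of $E^{-1}$, together with lifts of a homogeneous basis of $\HH^\vee$, cuts out $\mathscr N$. By Riemann--Roch,
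\[
\on{rk}E^0-\on{rk}E^{-1}-\dim\HH=\deg D\cdot\dim G/B .
\]
So the number of these equations equals the codimension of their zero locus. They are homogeneous of positive degree, and therefore form a regular sequence in any order. Both claims follow.
\end{proof}

\sub{Opers.}
An oper on $\bD^\times$ has a unique canonical form
\[
\nabla=d+\Big(x_-+\sum v_m\Big)dz,\qquad v_m\in V_m\lz .
\]
For $a\in V^-\lz$, let $f_a$ be the function $\Res\,(a,\sum v_m)\,dz$ on the ind-scheme $\Op(\bD^\times)$. Let $\Op_D(\bD)$ be the subscheme where $v_m\in z^{-n(m+1)}V_m[[z]]$, and put
\[
\Op_D=\Op(\Sigma^o)\cap\Op_D(\bD),\qquad R=\bC[\Op_D],\qquad R^{\mathrm{loc}}=\bC[\Op_D(\bD)].
\]
The scheme $\Op_D$ is an affine space over $\HH$. The gauge transformation $z^{n\rho}$ takes a point of $\Op_D(\bD)$ to
\begin{equation}\label{lattice}
d+z^{-n}\Big(x_--nz^{n-1}\rho+\sum z^{n(m+1)}v_m\Big)dz,
\end{equation}
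and so extends it to a bundle on $\bD$ whose connection has poles bounded by $D$. In this way $\Op_D$ classifies the points of $\Loc_D$ with a Borel reduction satisfying the oper condition, with $L$ in place of $K$ \cite[\S3.8]{bd}.

The invariant polynomials of the polar part of a connection give a map $\varpi:\Loc_D\to\PP$. For $w\in V$, the element $x_-+s\rho+w$ is conjugate under $\exp(-sx_+/2)$ to $x_-+\frac14s^2x_++w$. So on \eqref{lattice}, the map $\varpi$ equals $(z^{n(m+1)}v_m\bmod z^n)_m$ plus a constant. In particular $\Op_D\to\PP$ is an affine surjection, whose fibers are affine spaces over $\HH_0$.

\begin{proposition}\label{opers}
The map $\Op_D\to\Loc_D$ is a locally closed embedding, and $\Loc_D$ is smooth along its image. The normal bundle has a filtration with associated graded $\HH_0^\vee\otimes\cO$.
\end{proposition}

\begin{proof}
The simple roots of the Borel reduction of an oper give line bundles isomorphic to $L$. As $\deg L>0$, this is the Harder--Narasimhan reduction. So $\Op_D$ is cut out by locally closed conditions over one Harder--Narasimhan stratum.

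The deformation complex is $\cC=[\Lg\xrightarrow{\nabla}\Lg\otimes L]$, where $\Lg$ now denotes the adjoint bundle. Filter it by $\cC^{\ge j}=[\Lg_{\ge j}\to\Lg_{\ge j-1}\otimes L]$. On the graded pieces the differential is $[x_-,\,\cdot\,]$. Their only cohomology sheaves are the cokernels $V_m\otimes L^{m+1}$, for $j=m+1$, and the kernels $V_m^-\otimes L^{-m}$, for $j=-m$. By \eqref{vanish}, every graded piece has hypercohomology in degree $1$ only. Hence $\bH^0(\cC)=\bH^2(\cC)=0$. The tangent space to $\Op_D$ is $\bH^1(\cC^{\ge0})$. The normal space is $\bH^1(\cC/\cC^{\ge0})$, with graded pieces $V_m^-\otimes H^1(L^{-m})$.
\end{proof}

\sub{The center at the critical level.}
Let $U$ be the completed enveloping algebra of the central extension $\hg$ of $\fg\lz$, at the critical level. Let $Z\subset U$ be the completed tensor product of the centers at the points of $S$. Put
\[
\bU=U/U\!\cdot z^n\fg[[z]],\qquad W=\fg\lz/z^n\fg[[z]],
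\]
so that $\gr\bU=\Sym W$ for the PBW filtration. Using a PBW basis, lift each $u\in U$ to an element $\tilde u$ at the level $\mathrm{crit}+\varepsilon\kappa$, where $\varepsilon^2=0$. For $f\in Z$, the formula
\[
\partial_f(u)=\varepsilon^{-1}[\tilde f,\tilde u]
\]
defines a continuous derivation of $U$.

\begin{theorem}[\cite{ff}; {\cite[\S\S3.7, 3.8]{bd}}]\label{ffthm}
There is an isomorphism $Z\cong\bC[\Op(\bD^\times)]$, compatible with rescaling of $z$, with the following properties (up to signs, which we suppress).
\begin{enumerate}
\item[(i)] For $a\in V_m^-\lz$, the element $f_a$ has PBW order at most $m+1$. Its symbol is the function $s_a(\phi)=\Res\,(a,p_m(\phi))\,dz$ of $\phi\in\fg^\vee\lz$.
\item[(ii)] The derivation $\partial_f$ preserves $Z$, and acts on it as the Hamiltonian vector field of $f$ for the Drinfeld--Sokolov bracket.
\item[(iii)] $Z$ acts on $\bU$ through $R^{\mathrm{loc}}$.
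\end{enumerate}
\end{theorem}

Explicitly, the Hamiltonian vector field of $f_a$ at $\nabla$ is the infinitesimal gauge transformation $\nabla\xi_a$, where $\xi_a=\xi_a(\nabla)\in\Lg\lz$ is the unique solution of
\begin{equation}\label{xi}
\xi_a\equiv a\bmod V^\perp\lz,\qquad\nabla\xi_a\in V\lz\,dz .
\end{equation}
It is a differential polynomial in $a$ and the $v_m$. Since $V\cap[x_-,\Lg]=0$, its component of lowest degree lies in $V^-\lz$. So for homogeneous $a$, \emph{the lowest component of $\xi_a$ is $a$}.

The Lie algebra $\fg_D$ acts on $\bU$ by right multiplication. This action accounts for the polar parts.

\begin{lemma}\label{polar}
The subalgebra $\bC[\PP]\subset R^{\mathrm{loc}}$ acts on $\bU$ by right multiplication, through an isomorphism onto the center of $U\fg_D$.
\end{lemma}

\begin{proof}
At a point with $n\ge1$, affine coordinates on $\PP$ are given by the $f_a$ with $a\in z^{j+m}V_m^-$ and $m(n-1)\le j\le(m+1)(n-1)$. The vector $f_a\cdot1$ is a sum of PBW monomials with at most $m+1$ factors from the spaces $z^i\fg$, $i\le n-1$, whose exponents $i$ add up to $j$. A negative exponent would force $j<m(n-1)$. Hence $f_a\cdot1\in U\fg_D$, and $f_a$ acts as right multiplication by this element. The element is central, because $f_a$ commutes with the right action. Its symbol is a Taylor coefficient of $p_m$, and these coefficients freely generate the invariants of $\Sym\fg_D$ \cite{rt}.
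\end{proof}

\sub{Localization.}
Let $HC$ be the category of smooth $U$-modules with a commuting right action of $\fg_D$, such that the action $v\mapsto\xi v-v\xi$ of $\fg[[z]]$ integrates to $G[[z]]$. It contains $\bU$. Let $\XX\to\Bun_G$ be the $G[[z]]$-torsor of trivializations on $\bD$, and let $\fg_{\mathrm{out}}$ be the bundle of Lie algebras $\Gamma(\Sigma^o;\ad)$ on $\XX$. For $\bM\in HC$, the derived localization $\Delta(\bM)\in\fC_D$ is obtained by descent from the Chevalley complex $\bigwedge^\bullet\fg_{\mathrm{out}}\otimes\bM$. We have $\Delta(\bU)=\cD_D$. The PBW filtration, with $\fg_{\mathrm{out}}$ in order $1$, induces the order filtration, and $T=[\fg_{\mathrm{out}}\to W]$.

On any object of $\fC_D$, the difference between the two infinitesimal actions of $G_D$ is an action of $\fg_D$. For $\Delta(\bM)$, it comes from the right action on $\bM$. By Lemma~\ref{polar}, $\bC[\PP]$ therefore acts on all objects of $\fC_D$. The Hecke functors $H_E$, for representations $E$ of $\LG$, act on $\fC_D$ at the points of $\Sigma^o$.

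\begin{theorem}[\cite{bd}]\label{bdthm}
Let $\bM\in HC$, and suppose that $\Delta(\bM)$ is a sheaf. Then $Z$ acts on $\Delta(\bM)$ through $\bC[\Op(\Sigma^o)]$. There are isomorphisms
\[
H_E\,\Delta(\bM)\cong\Delta(\bM)\otimes_{\bC[\Op(\Sigma^o)]}E_{\Op},
\]
natural in $\bM$ and compatible with tensor products in $E$. Here $E_{\Op}$ is the flat bundle on $\Sigma^o$ associated with the universal oper.
\end{theorem}

\noindent See \cite[\S\S5.4, 5.5, 7.14]{bd}, and \cite{fr,zhu} for accounts with level structures. The proof inserts the vacuum module at a moving point of $\Sigma^o$. It is therefore insensitive to the module at $S$, and commutes with the action of $G[[z]]$.

In particular, $\cD_D$ is a sheaf by Proposition~\ref{flat}, and $R$ acts on it. On a chart, lifting a homogeneous basis from $\gr\cD_D$ shows that $\cD_D$ is a non-zero free $R$-module.

\section{Computation of higher cohomologies}

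\sub{The classical case.}
Regard $\Sym W$ as the algebra of functions of $\phi\in z^{-n}\fg^\vee[[z]]$. For $a\in V_m^-\lz$ we have the invariant $s_a\in\Sym^{m+1}W$. We also have a $1$-cocycle $e_a$ on $\fg[[z]]$, with values in $\Sym^mW$:
\[
e_a(\xi)(\phi)=\frac{d}{d\varepsilon}\Big|_{\varepsilon=0}\Res\big(a,\,p_m(\phi+\varepsilon\,\kappa(d\xi/dz))\big)\,dz .
\]
The first depends only on $a\bmod z^{n(m+1)}$, and the second only on $a\bmod z^{nm}$. Multiplying $\phi$ by $z^n$ turns the following statement into Theorem~B of \cite{fgt}.

\begin{theorem}[\cite{fgt}]\label{fgtthm}
For any $n\ge0$, the algebra $H^\bullet(G[[z]];\Sym W)$ is free skew-commutative. It is generated by the $s_a$, for $a\in V_m^-\lz/z^{n(m+1)}V_m^-[[z]]$, and the $e_a$, for $a\in V_m^-\lz/z^{nm}V_m^-[[z]]$.
\end{theorem}

These classes define classes in $H^\bullet(\Bun_G;\Sym T)$, by pull-back to $\Bun_G$ followed by the map $W\to T$.

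\begin{theorem}\label{classical}
The classes $s_a$ and $e_a$ on $\Bun_G$ depend only on the images of $a$ in $\HH^\vee$ and $\HH_0^\vee$, respectively. They give an isomorphism of algebras
\[
\Sym\HH^\vee\otimes{\textstyle\bigwedge}^\bullet\HH_0^\vee\;\xrightarrow{\ \sim\ }\;H^\bullet(\Bun_G;\Sym T).
\]
\end{theorem}

For $D=0$ this is proved in \cite[\S4]{ft}. We localize the question on the symmetric powers of $\Sigma$, using the Atiyah class as in \cite{fgt}. The complements of finite type open substacks of $\Bun_G$ have arbitrarily large codimension. So, for fixed $i$, a single such substack computes $H^i$ of all \emph{flat} quasi-coherent sheaves. This justifies the base changes and direct limits below. We need one consequence of Teleman's Borel--Weil--Bott theorem \cite{te}.

\begin{lemma}\label{bwb}
Let $Y\subset\Sigma$ be finite and non-empty, and let $E$ be a rational representation of $G_Y[[z]]=\prod_{y\in Y}G[[z]]$. Pull-back identifies $H^\bullet(G_Y[[z]];E)$ with the cohomology of the associated bundle on $\Bun_G$.
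\end{lemma}

\begin{proof}
It suffices to show that $H^\bullet(\XX_Y;\cO)=\bC$, where $\XX_Y$ is the torsor of trivializations near $Y$. The loop group at each $y\in Y$ acts on this cohomology, and its subgroup schemes act rationally. A vector of weight $\lambda$ for the maximal torus at $y$ is killed by $z^N\fg_\alpha$, for all roots $\alpha$ and large $N$. The $\mathrm{SL}(2)$ generated by $z^{\pm N}\fg_{\pm\alpha}$ then gives $\langle\lambda,\alpha^\vee\rangle\ge0$ for all $\alpha$, so $\lambda=0$. Thus the torus acts trivially, and so does its normal closure $G[[z]]$. Now $H^\bullet(G_Y[[z]];\bC)=\bC$ by Theorem~\ref{fgtthm}. The descent spectral sequence gives $H^\bullet(\XX_Y;\cO)=H^\bullet(\Bun_G;\cO)$, which is $\bC$ by \cite{te}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classical}]
Let $\cA_r$ be the part invariant under permutations in the derived direct image of $(\ad(-D)[1])^{\boxtimes r}$ along $\Bun_G\times\Sigma^r\to\Sigma^{(r)}$. By the K\"unneth formula,
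\[
\RG(\Sigma^{(r)};\cA_r)=\RG(\Bun_G;\Sym^rT).
\]
Direct image under addition of divisors defines a symmetric monoidal structure on complexes over $\coprod_r\Sigma^{(r)}$. For this structure, $\cA=\bigoplus\cA_r$ is a commutative algebra and $\bigoplus_r\RG$ is a monoidal functor.

For the diagonal $\delta:\Sigma\to\Sigma^r$ we have
\[
\delta^!(\ad(-D)[1])^{\boxtimes r}=\ad^{\otimes r}\otimes KL^{-r}[1].
\]
Permutations act on the right side without signs, because the sign from the shifts cancels the sign on the determinant of the normal bundle. The polynomial $p_m$ is a map $V_m^-\to\Sym^{m+1}\ad$. Contracting it, by $\kappa$, with the Atiyah class of the universal bundle along $\Sigma$ gives a map $V_m^-\to\Sym^m\ad\otimes K[1]$. By adjunction we obtain
\begin{equation}\label{gens}
\delta_*(V_m^-\otimes KL^{-m-1})[1]\to\cA_{m+1},\qquad\delta_*(V_m^-\otimes L^{-m})\to\cA_m ,
\end{equation}
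where $\delta$ now denotes the diagonal in the symmetric power. Let $\cB$ be the free commutative algebra on the sources of these maps. We claim that $\cB\to\cA$ is a quasi-isomorphism.

We first compare local cohomologies at a closed point $\sum r_y\,y$ of $\Sigma^{(r)}$. The local cohomology of $\ad(-D)[1]$ at $y$ is the bundle associated with $W_y=\fg\lz/z^n\fg[[z]]$, where $n\ge0$ is the multiplicity of $D$ at $y$. By Lemma~\ref{bwb}, the local cohomology of $\cA$ is therefore
\[
\bigotimes\nolimits_yH^\bullet(G[[z]];\Sym^{r_y}W_y).
\]
That of $\cB$ is the tensor product over $y$ of the parts of weight $r_y$ in the free skew-commutative algebras on
\[
V_m^-\otimes H^1_y(KL^{-m-1})\ \ (\text{degree }0,\text{ weight }m+1),\qquad V_m^-\otimes H_y^1(L^{-m})\ \ (\text{degree }1,\text{ weight }m).
\]
By local duality, the adjunction map $\delta_*\delta^!\to\mathrm{id}$ is the transpose of the pointwise product of Higgs fields on the disk. The Atiyah class on the disk is pulled back from $BG[[z]]$, where it is the cocycle $\xi\mapsto d\xi$. So the maps \eqref{gens} send these generators to the classes $s_a$ and $e_a$, up to non-zero constants. By Theorem~\ref{fgtthm}, the two local cohomologies agree.

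A non-zero quasi-coherent complex on $\Sigma^{(r)}$ has a non-zero derived fiber at some point. That point gives a closed point after extending scalars to an algebraic closure of its residue field, and the local cohomology there is non-zero. This algebraic closure is abstractly isomorphic to $\bC$, so the previous paragraph applies to it. Taking for our complex the cone of $\cB\to\cA$ proves the claim.

Now take global sections. By \eqref{vanish}, the generators of $\cB$ contribute $\HH^\vee$ in degree $0$ and $\HH_0^\vee$ in degree $1$. The map from local cohomology at $S$ to global cohomology identifies their images with the $s_a$ and the $e_a$.
\end{proof}

\sub{Quantization.}\label{twist}
Choose homogeneous $a_1,\dots,a_d\in V^-\lz$ whose images form a basis of $\HH_0^\vee$, and write $\partial_i=\partial_{f_{a_i}}$. Put $O_k=\bC[t_1,\dots,t_d]/(t_1,\dots,t_d)^k$. Then
\[
\Phi=\exp\Big(\sum t_i\partial_i\Big)
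\]
is a continuous automorphism of $U\otimes O_k$. Let $\bU_k$ be the space $\bU\otimes O_k$, on which $u\in U$ acts by $\Phi(u)$. Every endomorphism of $\bU$ remains an endomorphism of $\bU_k$. So $\bU_k$ keeps the \emph{untwisted} actions of $R^{\mathrm{loc}}$ and, on the right, of $\fg_D$.

The bimodule $\bU_k$ is smooth, and its $t$-adic filtration exhibits it as a successive extension of copies of $\bU$. It lies in $HC$. Indeed, under $v\mapsto\xi v-v\xi$ each vector generates a finitely generated module over a noetherian ring $U(\fg[z]/z^N)$. The graded pieces of that module are finitely generated and integrable. Hence the module is finite-dimensional, with $z\fg[[z]]$ acting nilpotently, and it integrates because $G$ is simply connected.

The quotient $\bE_i=\bU\otimes\bC[t_i]/t_i^2$ of $\bU_2$ is a self-extension of $\bU$. Its localization defines a class $\tau_i\in\Ext^1(\cD_D;\cD_D)$.

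\begin{theorem}\label{quantum}
The products $\tau_{i_1}\cdots\tau_{i_s}$, with $i_1<\dots<i_s$, form a basis of $H^\bullet(\Bun_G;\cD_D)=\Ext^\bullet(\cD_D;\cD_D)$ over $R$.
\end{theorem}

\begin{proof}
We compute the symbol of $\tau_i$. Write $a=a_i\in V_m^-\lz$. Give $\varepsilon$ PBW order $1$, so that the bracket of symbols is $\{\xi,\eta\}=[\xi,\eta]+\varepsilon\Res\kappa(d\xi,\eta)$. For $\xi\in\fg\lz$, the commutator $[\tilde f_a,\xi]$ has order at most $m+1$. Since $s_a$ is invariant, its symbol is $\pm\varepsilon\,e_a(\xi)$. Thus $\partial_i(\xi)$ has order at most $m$, with symbol $\pm e_a(\xi)$.

Filter $\bE_i$ by $F_r\bE_i=F_r\bU\oplus t_iF_{r+m}\bU$. This filtration is preserved by $G[[z]]$ and raised at most one step by $\hg$. The associated graded is the equivariant self-extension of the module $\Sym W$ with class $\pm e_a$. Consequently, composition with $\tau_i$ is induced by compatible maps
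\[
H^q(\Bun_G;F_r\cD_D)\to H^{q+1}(\Bun_G;F_{r+m}\cD_D),
\]
and the corresponding map on $H^\bullet(\Bun_G;\Sym T)$ is multiplication by $\pm e_a$.

Choose also homogeneous $b_j$ whose images form a basis of $\HH^\vee$. The $f_{b_j}$ are affine coordinates on $\Op_D$, and they act on $\cD_D$ by filtered maps with symbols $s_{b_j}$. Apply the ordered monomials in the $f_{b_j}$ and in distinct $\tau_i$ to the section $1$. By Theorem~\ref{classical}, the symbols of the resulting classes form a basis of $H^\bullet(\Bun_G;\Sym T)$. By induction on $r$, the monomials of order at most $r$ form a basis of $H^\bullet(\Bun_G;F_r\cD_D)$. Lemma~\ref{finite} below lets us pass to the limit.
\end{proof}

It remains to deal with the infinite type of $\Bun_G$. The weight argument follows \cite{tw} and \cite[\S4]{ft}.

\begin{lemma}\label{finite}
There is an open substack $\fU\subset\Bun_G$ of finite type which computes the cohomology of every $F_r\cD_D$, of $\cD_D$, and of any direct sum of copies of $\cD_D$. In particular, $H^\bullet(\Bun_G;\cD_D)=\varinjlim H^\bullet(\Bun_G;F_r\cD_D)$.
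\end{lemma}

\begin{proof}
Let $\fS$ be the Harder--Narasimhan stratum whose type is the dominant rational coweight $\mu$. For all but finitely many strata, there is a simple root $\alpha$ with $\alpha(\mu)>\deg L$. We show that $\RG_\fS(\Sym^rT)=0$ for these strata and all $r$.

Let $M$ be the Levi subgroup of the maximal parabolic attached to $\alpha$, and let $\fS_M\subset\Bun_M$ be its stratum of type $\mu$. A central $\mathrm{GL}(1)\subset M$ gives a grading $\fg=\bigoplus\fg_j$, in which the nilpotent radical has positive degrees. Fix a bundle in $\fS_M$, and write $\fg_j$ also for the associated vector bundles. For $j>0$, all Harder--Narasimhan slopes of $\fg_j$ exceed $\deg L$. So $H^1(\fg_j)$, $H^1(\fg_j(-D))$ and $H^0(\fg_{-j})$ vanish, and Riemann--Roch gives
\begin{equation}\label{margin}
h^1(\fg_{-j})-h^0(\fg_j(-D))=\deg L\cdot\dim\fg_j .
\end{equation}
The map $\fS\to\fS_M$ is the classifying stack of a unipotent group scheme, with Lie algebra $\mathfrak a=\bigoplus_{j>0}H^0(\fg_j)$. Let $\nu$ be the normal bundle of $\fS$. Filter the local cohomology by order of pole and push it forward to $\fS_M$. The graded pieces are computed by the complexes
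\[
{\textstyle\bigwedge}^\bullet\mathfrak a^\vee\otimes\Sym^k\nu\otimes\det\nu\otimes\Sym^rT .
\]
The $\mathrm{GL}(1)$-weights of the first two factors are at most $0$. The weight of $\det\nu$ is $-\sum_{j>0}j\,h^1(\fg_{-j})$. The part of $T$ of positive weight is $\bigoplus_{j>0}H^0(\fg_j(-D))[1]$. It is odd, so the weights of $\Sym^rT$ are at most $\sum_{j>0}j\,h^0(\fg_j(-D))$. By \eqref{margin}, all total weights are negative. A complex with only non-zero central weights has no cohomology on $\fS_M$, which proves the vanishing.

Let $\fU$ be a finite open union of strata containing all the exceptional ones, and let $\fU'$ be any larger such union. Restriction from $\fU'$ to $\fU$ is an isomorphism on the cohomology of each $\Sym^rT$, hence of each $F_r\cD_D$. On stacks of finite type, cohomology commutes with direct limits of sheaves. So the same holds for $\cD_D$ and for direct sums of its copies. Finally, take the inverse limit over $\fU'$.
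\end{proof}

\section{Deformation to all orders and the Hecke property}

Let $\hLoc_D=\on{Spf}\widehat R$ be the formal completion of $\Loc_D$ along $\Op_D$. Let $J\subset\widehat R$ be the ideal of $\Op_D$, put $R_k=\widehat R/J^k$, and let $\cE$ be the universal connection. The category $\Coh(\hLoc_D)$ consists of the finitely generated $\widehat R$-modules killed by a power of $J$. By a \emph{deformation of $\cD_D$ over $\hLoc_D$} we mean a compatible system of sheaves $\cF_k\in\fC_D$ with flat actions of $R_k$, such that $\cF_1$ is $\cD_D$ with its action of $R$.

\begin{theorem}\label{main}
Let $G$ be semi-simple and simply connected, and let $\deg K_\Sigma(D)>0$. There is a deformation $\cF$ of $\cD_D$ over $\hLoc_D$ with the following properties.
\begin{enumerate}
\item[(i)] The exact functor $\Psi(\cS)=\cF\otimes_{\widehat R}\cS$ gives an equivalence from $\mathbf D^b\Coh(\hLoc_D)$ to the thick closure of $\cD_D$ in $\fC_D$. It identifies $\Coh(\hLoc_D)$ with the category of successive extensions of sheaves admitting a finite presentation by copies of $\cD_D$.
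\item[(ii)] The isomorphisms of Theorem~\ref{bdthm} for $\cD_D$ extend to $\widehat R$-linear isomorphisms $H_E\,\cF\cong\cF\otimes_{\widehat R}E_\cE$ over $\Sigma^o$, compatible with tensor products. The center $\bC[\PP]$ of $U\fg_D$ acts on $\cF$ through the polar part map $\varpi$.
\item[(iii)] Every deformation of $\cD_D$ over $\hLoc_D$ satisfying (ii) is isomorphic to $\cF$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
\begin{enumerate}
\item[(i)] The algebra $\RHom(\cD_D;\cD_D)$ is $A_\infty$-isomorphic to the strictly skew-commutative algebra $\Omega^\bullet[\Op_D/\PP]$, with zero differential.
\item[(ii)] For every $\omega\in\Op_D$, the eigensheaf $\cF_\omega=\cD_D\otimes_R\bC_\omega$ satisfies $\Ext^\bullet(\cF_\omega;\cF_\omega)\cong\bigwedge^\bullet T_\omega\Loc_D$. Its formal deformation space in $\fC_D$ is the formal neighborhood of $\omega$ in $\Loc_D$, and all its deformations are Hecke eigensheaves.
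\end{enumerate}
\end{corollary}

We take $\cF_k=\Delta(\bU_k)$, with $\bU_k$ as in \S\ref{twist}. This is a successive extension of copies of $\cD_D$, hence a sheaf, and $R^{\mathrm{loc}}\otimes O_k$ acts on it. The first task is to find its support.

By Theorem~\ref{ffthm}(ii), $\Phi$ preserves $Z\otimes O_k$ and acts there as a Hamiltonian flow on $\Op(\bD^\times)$. Write $\nabla_1$ for the image of $\nabla_0$ under this flow. Let
\[
Y_k=\on{Spec}A_k\ \subset\ \Op_D(\bD)\times\on{Spec}O_k
\]
be the closed subscheme of pairs $(\nabla_0,t)$ for which $\nabla_1$ lies in $\Op(\Sigma^o)$. Thus $Y_1=\Op_D$. Choose an algebra section $R\to R^{\mathrm{loc}}$ of the restriction map, which is possible because $R$ is a polynomial ring.

\begin{lemma}\label{support}
The algebra $R^{\mathrm{loc}}\otimes O_k$ acts on $\cF_k$ through $A_k$. The map $R\otimes O_k\to A_k$ is an isomorphism, and $\cF_k$ is flat over $A_k$.
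\end{lemma}

\begin{proof}
An element $f\in Z$ acts on $\bU_k$ as the image of $\Phi(f)$ in $R^{\mathrm{loc}}\otimes O_k$. By Theorem~\ref{bdthm}, it kills $\cF_k$ if it vanishes on $\Op(\Sigma^o)$. This is the first claim. The map $R\otimes O_k\to A_k$ is onto modulo the nilpotent ideal $(t)$, hence onto. On a chart, the $t$-adic associated graded of $\cF_k$ is $\cD_D\otimes O_k$. So lifts of an $R$-basis of $\cD_D$ form a non-empty basis of $\cF_k$ over $R\otimes O_k$. This gives injectivity and flatness.
\end{proof}

\begin{proposition}\label{glue}
There is an isomorphism $\varinjlim Y_k\cong\hLoc_D$ which is the identity on $\Op_D$. Under it, $\cE|_{\Sigma^o}$ becomes the flat bundle underlying the oper $\nabla_1$, and $\cE|_\bD$ becomes the extension \eqref{lattice} of $\nabla_0$.
\end{proposition}

\begin{proof}
Work with the universal point of $Y_k$. The flow $\nabla_s$ is polynomial in the time $s$, because the $t_i$ are nilpotent. By \eqref{xi}, it satisfies
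\[
\frac{d}{ds}\nabla_s=\nabla_s\eta_s,\qquad\eta_s=\sum t_i\,\xi_{a_i}(\nabla_s).
\]
By nilpotence again, the equation $\dot g_sg_s^{-1}=-\eta_s$, with $g_0=1$, has a unique solution in $\LG(A_k\lz[s])$. The connection $g_s^{-1}\nabla_sg_s$ is constant in $s$. So $g=g_1$ carries $\nabla_0$ to $\nabla_1$, and
\[
g\equiv1-\sum t_i\,\xi_{a_i}(\nabla_0)\mod(t)^2 .
\]
Use $g$ to glue the extension \eqref{lattice} of $\nabla_0$ on $\bD$ to the oper $\nabla_1$ on $\Sigma^o$. This defines compatible maps $Y_k\to\Loc_D$, and for $k=1$ it is the inclusion of $\Op_D$.

Both formal schemes are smooth, by Lemma~\ref{support} and Proposition~\ref{opers}. It remains to see that the map is an isomorphism on the normal spaces to $\Op_D$. Take a tangent vector to $Y_2$ lying over $\partial/\partial t_i$. The corresponding deformation is an oper on $\bD$ and an oper on $\Sigma^o$. Its class in the normal space $\bH^1(\cC/\cC^{\ge0})$ is therefore represented by the gluing cochain $\pm\xi_{a_i}$ on $\bD^\times$. The lowest component of $\xi_{a_i}$ is $a_i$. So the leading term of this class, for the filtration of Proposition~\ref{opers}, is the image of $\pm a_i$ in $\HH_0^\vee$. These images form a basis, by the choice of the $a_i$.
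\end{proof}

We use this isomorphism to identify $A_k$ with $R_k$, and $\widehat R$ with $R[[t_1,\dots,t_d]]$. Then $\cF=(\cF_k)$ is a deformation of $\cD_D$ over $\hLoc_D$.

\begin{proof}[Proof of Theorem \ref{main}, (i) and (ii)]
The functor $\Psi$ is exact by flatness, so it extends to the bounded derived category. It sends $R$ to $\cD_D$. By the Artin--Rees lemma and the Koszul resolution, $\Ext^\bullet(R;R)$ in $\Coh(\hLoc_D)$ is the exterior algebra over $R$ on the classes of the extensions $R[t_i]/t_i^2$. The functor $\Psi$ sends these extensions to $\Delta(\bE_i)$, whose classes are the $\tau_i$. By Theorem~\ref{quantum}, it induces an isomorphism
\[
\Ext^\bullet(R;R)\xrightarrow{\ \sim\ }\Ext^\bullet(\cD_D;\cD_D).
\]
Since $R$ is a regular ring, the thick closure of $R$ is all of $\mathbf D^b\Coh(\hLoc_D)$. Hence $\Psi$ is fully faithful. Its source is idempotent complete, so its image is the thick closure of $\cD_D$. By exactness and full faithfulness, finitely generated $R$-modules correspond to sheaves finitely presented by $\cD_D$, and extensions correspond to extensions. This proves (i).

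For (ii), apply Theorem~\ref{bdthm} to $\bU_k$. The algebra $\bC[\Op(\Sigma^o)]$ acts on $\cF_k$ through the map $\nabla_1:Y_k\to\Op(\Sigma^o)$. So the eigenvalue is $\cE|_{\Sigma^o}$, by Proposition~\ref{glue}. Naturality in the module gives $R_k$-linearity and compatibility as $k$ varies. The right action of $\fg_D$ on $\bU_k$ was not twisted. By Lemma~\ref{polar}, the center of $U\fg_D$ acts through $\varpi(\nabla_0)$, which equals $\varpi(\cE)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The derived endomorphism algebra of $R$ over $R[[t]]$ is the tensor product of $R$ with that of $\bC$ over $\bC[t]$, which is formal and exterior. Send $\tau_i$ to $df_{a_i}$; these differentials form a basis of $\Omega^1[\Op_D/\PP]$. This proves (i). For (ii), note that $\cF_\omega=\Psi(\bC_\omega)$. A flat deformation of $\cF_\omega$ over a local Artin algebra is a successive extension of copies of $\cF_\omega$. It therefore comes from a flat deformation of $\bC_\omega$, that is, from a point of $\hLoc_D$ centered at $\omega$. Now use Theorem~\ref{main}(ii).
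\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(iii)]
Let $\cF'$ be another deformation satisfying (ii). By flatness, the $J$-adic associated graded of $\cF'_k$ is $\cD_D\otimes_R\gr R_k$. By (i), $\cF'_k=\Psi(N_k)$ for an $\widehat R$-module $N_k$ with a second, commuting action of $R_k$, for which it is free of rank one. Choose compatible generators. The first action is then given by an algebra map $\theta:\widehat R\to\widehat R$ inducing the identity on $R$, and $\cF'\cong\theta^*\cF$. The condition on the center says that $\theta$ preserves $\varpi$. We show that $\theta=\mathrm{id}$.

The sheaf $\cF'$ has both $\cE$ and $\theta^*\cE$ as eigenvalues. The functor $Q\mapsto\cF'_k\otimes_{R_k}Q$ is fully faithful on projective $R_k$-modules. This follows from (i) in finite rank, and from Lemma~\ref{finite} in general. Apply it to the spaces of sections over $\Sigma^o$ of the associated flat bundles. By Tannaka duality we get an isomorphism $h:\theta^*\cE\cong\cE$ over $\Sigma^o$, equal to the identity modulo $J$.

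Suppose that $\theta$ and $h$ are the identity modulo $J^k$. Modulo $J^{k+1}$, the difference $\theta-\mathrm{id}$ is a section of $T\Loc_D|_{\Op_D}\otimes J^k/J^{k+1}$, tangent to the fibers of $\varpi$. The corresponding first-order deformations are trivialized over $\Sigma^o$ by $h$. By Lemma~\ref{rigid} below, the trivialization extends over $\Sigma$ at a dense set of opers. At those points the section vanishes, and so does $h-1$, because $\bH^0(\cC)=0$. By density, $\theta$ and $h$ are the identity modulo $J^{k+1}$. Induction on $k$ completes the proof.
\end{proof}

\begin{lemma}\label{rigid}
For $\omega$ in a Zariski dense subset of $\Op_D$, the following holds. If a first-order deformation of $\omega$ in $\Loc_D$ preserves $\varpi$, then any trivialization of it over $\Sigma^o$ extends over $\Sigma$.
\end{lemma}

\begin{proof}
Require the leading term of $\omega$ to be regular semi-simple where $n\ge2$. Where $n=1$, require that no root take an integer value on the semi-simple part of the residue. Such opers are dense, since $\Op_D\to\PP$ is an affine surjection. On $\bD$ we can then write $\nabla=d+q$, with $q\in z^{-n}\,{}^L\fh[[z]]\,dz$, and with $q=0$ if $n=0$. A deformation trivialized over $\Sigma^o$ is given by an element $\xi\in\Lg\lz$ with $\nabla\xi\in z^{-n}\Lg[[z]]\,dz$. We must show that $\xi$ has no pole. If a root component of $\xi$ had a pole of order $l>0$, the same component of $\nabla\xi$ would have a pole of order $l+\max(n,1)>n$. So we may assume that $\xi$ is Cartan valued, and then $d\xi$ is the variation of $q$. The map from the polar part of $q$ to $\PP$ is \'etale, by regularity. As $\varpi$ is preserved, $d\xi$ has no pole, and neither has $\xi$.
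\end{proof}

\section{Fixed polar parts and parabolic bundles}

We now pass from weakly equivariant modules to ordinary twisted $\cD$-modules. For $\chi\in\PP$, write $\Op_{D,\chi}\subset\hLoc_{D,\chi}$ for the fibers of $\varpi$, and $U_\chi$ for the central quotient of $U\fg_D$. We use the antipode to pass between left and right $\fg_D$-modules.

A linear form $\psi$ on $\fh_D$ defines twisted differential operators on $G_D/B_D$. The center of $U\fg_D$ maps to scalars in this algebra, by the character $\chi\in\PP$ with which it acts on the corresponding Verma module. Together with the critical twist, $\psi$ also defines twisted differential operators $\cD_\psi$ on $\Bun_{G,D}/B_D$, the stack of bundles with a Borel reduction along $D$. For reduced $D$, this is the stack of parabolic bundles.

\begin{theorem}\label{parabolic}
Assume that the restriction of $\psi$ to $z^{n-1}\fh$ is regular at each point where $n\ge2$. No assumption is made where $n=1$. Then $\mathbf D^b\Coh(\hLoc_{D,\chi})$ is equivalent to the thick closure of $\cD_\psi$ in the derived category of twisted $\cD$-modules on $\Bun_{G,D}/B_D$, compatibly with the Hecke functors over $\Sigma^o$. Moreover,
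\[
H^\bullet(\Bun_{G,D}/B_D;\cD_\psi)\cong\Omega^\bullet[\Op_{D,\chi}].
\]
\end{theorem}

\begin{proof}
Weak equivariance can be expressed through strong invariants:
\begin{equation}\label{weak}
\fC_D=\big(\cD^s\text{-mod}(\Bun_{G,D})\otimes U\fg_D\text{-mod}\big)^{G_D}.
\end{equation}
Define $\fC_{D,\chi}$ by the same formula with $U_\chi$. The algebra $U\fg_D$ is flat over its center \cite{ef}, so the forgetful functor $\fC_{D,\chi}\to\fC_D$ has as left adjoint the derived fiber at $\chi$. By Theorem~\ref{main}(ii), $\Psi$ induces a functor $\Psi_\chi:\mathbf D^b\Coh(\hLoc_{D,\chi})\to\fC_{D,\chi}$. Now $R$, $\widehat R$ and $\cD_D$ are flat over $\bC[\PP]$. By adjunction and Theorem~\ref{main}(i),
\[
\RHom_{\hLoc_{D,\chi}}(\cO_{\Op_{D,\chi}};\cS)=\RHom_{\hLoc_D}(R;\cS)=\RHom_{\fC_D}(\cD_D;\Psi\cS),
\]
and the last complex is $\RHom_{\fC_{D,\chi}}(\Psi_\chi\cO_{\Op_{D,\chi}};\Psi_\chi\cS)$. So $\Psi_\chi$ is fully faithful, for every $\chi$.

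By Lemma~\ref{bb} below, derived localization from $U_\chi$-modules to twisted $\cD$-modules on $G_D/B_D$ is fully faithful. This functor and its right adjoint $\RG$ are continuous and $G_D$-equivariant. Inserting them in \eqref{weak} gives a fully faithful functor from $\fC_{D,\chi}$ to twisted $\cD$-modules on $\Bun_{G,D}/B_D$. It commutes with the Hecke functors, which act on the first factor. It takes $\Psi_\chi\cO_{\Op_{D,\chi}}$ to $\cD_\psi$, because both objects corepresent global sections. This proves the equivalence. The formula for the cohomology is the fiber at $\chi$ of Corollary~\ref{cor}(i).
\end{proof}

\begin{lemma}\label{bb}
For $\psi$ as in Theorem~\ref{parabolic}, the $\psi$-twisted differential operators on $G_D/B_D$ have global sections $U_\chi$ and no higher cohomology.
\end{lemma}

\begin{proof}
We may treat one point of $D$ at a time. For $n=1$ the statement is in \cite{bb}, for every $\psi$. Let $n\ge2$, and let $\gamma\in\fh^\vee$ be the restriction of $\psi$ to $z^{n-1}\fh$. The space $G_D/B_D$ is the scheme of jets of $G/B$ modulo $z^n$, and is affine over $G/B$. We use the Kazhdan filtration. In it, the $i$-th Taylor coefficient $u_i$ of a local coordinate on $G/B$ has degree $i$, while $\partial/\partial u_i$ and $z^i\fg$ have degree $n-1-i$. All degrees are non-negative, and commutators lower the degree by $n-1>0$.

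The terms in the action of $z^j\fg$ that involve $\psi|_{z^i\fh}$ have degree $i-j$. So only $\gamma$ survives in the associated graded. The graded sheaf of differential operators is thus the structure sheaf of the jet scheme of $G\times^B(\gamma+\fb^\perp)$. Since $\gamma$ is regular, the moment map identifies $G\times^B(\gamma+\fb^\perp)$ with the affine variety $\{p_m=p_m(\gamma)\}\subset\fg^\vee$. Hence there is no higher cohomology. By the proof of Lemma~\ref{polar}, the equations of the jet scheme of this variety are the symbols of generators of the kernel of $\chi$. So the map from $U_\chi$ to the global sections is an isomorphism on associated graded spaces, and therefore an isomorphism.
\end{proof}

\end{document}
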